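# Selmer groups in analytic rank zero from one special divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peng proved the rank zero Beilinson–Bloch–Kato conjecture, at admissible primes, for conjugate self-dual cuspidal representations of $GL_{2r}$ of minimal weight over a CM field. We give a simpler proof of a stronger statement. It uses one Kudla–Rapoport divisor, with isolated singularities, in a Shimura variety with good reduction.

## 1. Introduction

Let $F\subset\mathbb C$ be a CM field with maximal totally real subfield $F^+$, and let $c$ be complex conjugation. A cuspidal representation $\Pi$ of $GL_{2r}(\mathbb A_F)$ is *relevant* if $\Pi^c\cong\Pi^\vee$ and its archimedean components are induced from the characters $(z/|z|)^{k}$, $k=1-2r,3-2r,\dots,2r-1$.

Fix a prime $\ell$, an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$, and a large finite extension $E/\mathbb Q_\ell$ with integers $O$ and uniformiser $\lambda$. Let $\rho=\rho_\Pi$ be the Galois representation of $\Pi$, twisted to have weight $-1$, so that $\rho^c\cong\rho^\vee(1)$. It is written $\rho_{\Pi,\lambda}(r)$ in [P].

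A Hermitian space is *standard indefinite* if it has signature $(n-1,1)$ at the given real place and $(n,0)$ at the others. Following [LTXZZ], we call $\lambda$ *cohomologically generic* if the mod $\lambda$ cohomology of the Shimura varieties of all such spaces of dimension $2r$ is concentrated in degree $2r-1$ after localisation at $\Pi$. The localisation is for the spherical Hecke algebra away from any sufficiently large finite set.

**Theorem 1.** *Let $\Pi$ be relevant and $\ell$ odd. Assume:*

1. *$\bar\rho$ and $\rho|_{G_{F(\mu_{\ell^\infty})}}$ are absolutely irreducible;*
2. *$\lambda$ is cohomologically generic.*

*If $L(\frac12,\Pi)\ne0$, then $H^1_f(F,\rho)=0$.*

**Corollary 2.** *Suppose that $\Pi$ has a supercuspidal component, or corresponds to $\mathrm{Sym}^{2r-1}$ of a modular elliptic curve over $F^+$ without geometric complex multiplication. If $L(\frac12,\Pi)\neq0$, then $H^1_f(F,\rho)=0$ for almost all $\ell$.*

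### Previous results

The case $r=1$ goes back to Kolyvagin, and Bertolini–Darmon [BD] gave a proof by level raising. Liu–Tian–Xiao–Zhang–Zhu [LTXZZ] extended that method to $GL_n\times GL_{n+1}$. Corato-Zanarella [Co] treated representations with a unitary Friedberg–Jacquet period.

The best result I know is Peng's [P, Theorem B], which gives the conclusion of Theorem 1 for *admissible* $\lambda$. I know of no other proof of it. Peng reduces the problem to an endoscopic Rankin–Selberg product and adapts the machinery of [LTXZZ]. This involves semistable models of two Shimura varieties, their weight spectral sequences, Tate cycles, arithmetic level raising through an $R=\mathbb T$ theorem, and a reciprocity law on a blow-up of the product. It also needs a hypothesis on the cohomology of Shimura varieties, whose proof for $F^+\neq\mathbb Q$ is deferred there to forthcoming work.

### What is new

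Admissibility includes $\ell\ge4r+2$, absolute irreducibility of $\bar\rho$ over $F(\mu_\ell)$, and condition (2). So Theorem 1 contains Theorem B of [P], and likewise Theorem D. Corollary 2 contains Theorems A and C. We drop the rigidity, big image and Fontaine–Laffaille conditions, and we allow $F^+=\mathbb Q$. We do not discuss Peng's conditional reduction in the orthogonal case.

The proof uses none of the machinery listed above, and quotes no result of [P] or [LTXZZ]. It has three steps.

- The $L$-value gives a nonzero Fourier coefficient of a theta series (§3).
- Such coefficients are degrees of special cycles on subvarieties of a special divisor. Comparison with the intersection matrix of these subvarieties shows that a special cycle is ramified (§§4–5).
- Global duality and Cramer's rule then bound the localisation of every Selmer class (§6).

Section 7 proves the case of Peng's cohomological hypothesis that we need.

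### Credit for ideas

The use of the Rallis formula, and of a Burger–Sarnak argument with dihedral parameters, is taken from [P]. The multiplicity count in Proposition 7 is modelled on [LTXZZ, §6.3]. Special cycles are used in a similar way in [Co] and by Sweeting [Sw], who also uses adjoint Selmer groups to control congruences. The divisor was studied by Terstiege and by Li–Rapoport–Zhang [LRZ]. The method of §7 follows Nekovář's use of Eichler–Shimura relations [Ne].

## 2. Quoted results

Let $U=U(r,r)$ be the quasi-split unitary group over $F^+$. Results (A)–(D) are also used in [P]. Results (E) and (F) take the place of the $R=\mathbb T$ theorem and of Fontaine–Laffaille theory.

**(A) Endoscopic classification** [Mok, KMSW, CZ, Mœ]. Consider the unitary group of a Hermitian space of dimension $2r$. Its automorphic representations with a given relevant base change are exactly the products of members of the local $L$-packets, each with multiplicity one. Locally:

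- members of an $L$-packet have the same central character;
- the infinitesimal parameter $w\mapsto\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$ is compatible with parabolic induction and is constant on Arthur packets;
- a discrete parameter trivial on $SL_2$ has a supercuspidal packet;
- an unramified parameter has an empty packet on the non-quasi-split group.

**(B) Galois representations** [CH, Ca]. Regular algebraic conjugate self-dual cuspidal representations are tempered. Their Galois representations are de Rham and compatible with local Langlands at all finite places. In particular, for relevant $\Pi'$, purity gives $H^1(F_w,\rho_{\Pi'})=0$ if $w\nmid\ell$. If $w\mid\ell$, it gives $H^1_f=H^1_g$ over every finite extension of $F_w$.

**(C) Rallis inner product formula** [Ya, §10]. Let $\xi$ be a cuspidal representation of $U$ with base change $\Pi$ and holomorphic discrete series at infinity. If $L(\frac12,\Pi)\ne0$, then $\xi$ is the theta lift of an irreducible automorphic representation $\pi$ of $U(V)$, for some totally positive definite $V$ of dimension $2r$. Here $\pi_\infty$ is trivial, and the base change of $\pi$ is $\Pi$ or $\Pi^\vee$, according to conventions.

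**(D) Local Fourier–Jacobi conjecture** [GI]. Take two tempered parameters for $p$-adic unitary groups of rank $2r$, and a Weil representation $\omega_1$. On one pure inner form, the two packets have members $\xi_1,\xi_2$ such that $\xi_2$ is a quotient of $\xi_1\otimes\omega_1$.

**(E) Adjoint Selmer groups** [Th, Theorem A]. If $\rho$ is absolutely irreducible over $F(\mu_{\ell^\infty})$, then $H^1_f(F^+,\mathrm{ad}\,\rho)=0$.

**(F) Limits of semistable representations** [Li]. Call a finite Galois module over an $\ell$-adic field *torsion semistable* if it is a subquotient of a lattice in a semistable representation with Hodge–Tate weights in $[-r,r]$. A lattice whose finite quotients are all torsion semistable is semistable.

Other standard results are stated where they are used.

## 3. A theta coefficient

Fix an additive character $\psi$, and a Hecke character $\mu$ of $F$ extending the quadratic character of $F/F^+$. For a totally positive definite $V$ of dimension $2r$, put $G=U(V)$ and $V_+=V\oplus Fe$ with $(e,e)=1$. Write $Q(x)$ for the Gram matrix of $x\in V_+^r$. The Siegel parabolic of $U$ acts in the Weil representation by
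$$\omega(n(b)m(a))\varphi(x)=\psi(\mathrm{tr}\,bQ(x))\,\mu(\det a)\,|\det a|_F^{r+1/2}\,\varphi(xa).\tag{1}$$

Let $f$ be a function on the finite set $\mathrm{Sh}=G(F^+)\backslash G(\mathbb A^\infty)/K$, with $K$ neat. Let $\varphi$ be a $K$-invariant Schwartz function on $V_+(\mathbb A^\infty)^r$. With the Gaussian at infinity, they give a holomorphic form $\Theta(f,\varphi)$ on $U$. Up to normalisation, its Fourier coefficients are
$$a_B(f,\varphi)=\sum_{s\in \mathrm{Sh}}f(s)\sum_{x\in V_+^r,\ Q(x)=B}\varphi(s^{-1}x).$$

Let $\varepsilon$ be the cyclotomic character. Let $F_\infty/F$ be cut out by $\rho,\rho^c,\varepsilon$, and let $F_0/F$ be cut out by their reductions. Both are Galois over $F^+$, and $\mathrm{Gal}(F_\infty/F_0)$ is pro-$\ell$.

**Proposition 3.** *There are $V$ and $\pi$ as in (C), $f\in\pi$, $\varphi$, and $\gamma\in G_{F^+}$ with the following properties.*

- *$\Theta(f,\varphi)$ generates a nonzero irreducible cuspidal representation $\xi'$, with a Galois representation $\rho'$ of weight $-1$.*
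- *$\gamma$ is conjugate to $c$ in $\mathrm{Gal}(F_\infty/F^+)$.*
- *$\Delta(\gamma)$ is an $\ell$-adic unit, where $\Delta(g)=\det(\varepsilon(g)+\rho'(g^2))$.*

*Proof.* Choose a prime $\mathfrak q$ of $F^+$ with $F^+_{\mathfrak q}=\mathbb Q_q$ and $q>\max(2r,\ell)$, unramified for $\Pi$ and $F_0$, whose Frobenius in $\mathrm{Gal}(F_0/F^+)$ is $c$. It is inert in $F$.

By local class field theory, $\mathbb Q_q$ has a totally ramified dihedral extension of degree $2q$. Take the sum of the plane representations in which a fixed rotation has eigenvalues $\zeta_q^{\pm i}$, for $1\le i\le r$. Restrict it to $F_{\mathfrak q}$ and twist by the unramified quadratic character. The result $\phi$ is a discrete parameter for $U$. A Frobenius lift $\gamma_0\in W_{\mathbb Q_q}$ maps to the rotation, so $\phi(\gamma_0^2)$ has eigenvalues $-\zeta_q^{\pm2i}$.

Let $\omega_1$ be the Weil representation attached to $Fe$. By (D), there are $\xi_{\mathfrak q}$ in the packet of $\Pi_{\mathfrak q}$ and $\kappa$ in the packet of $\phi$ such that $\kappa$ is a quotient of $\xi_{\mathfrak q}\otimes\omega_{1,\mathfrak q}$. By (A), they live on the quasi-split group and $\kappa$ is supercuspidal. The centre is compact, so $\kappa$ is also a subrepresentation.

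Extend $\xi_{\mathfrak q}$ to $\xi$ as in (C), and let $V,\pi$ be given by (C). For fixed $f\neq0$ in $\pi$, the forms $\Theta(f,\varphi)$ are the sums of products $g\vartheta$. Here $g\in\xi$ is holomorphic and $\vartheta$ is a holomorphic theta function of $Fe$. These products have only positive definite Fourier coefficients, so they are cuspidal and form a semisimple module.

We claim that $\kappa$ occurs in this module. Fixing a vector away from $\mathfrak q$ and evaluating at $1$ defines a functional on $\xi_{\mathfrak q}$. These functionals separate points, because $U(F^+)$ is dense in $U(F^+_{\mathfrak q}\times(F^+\otimes\mathbb R))$. The analogous functionals separate points of $\omega_{1,\mathfrak q}$: shrink the support away from $\mathfrak q$ around one rational vector. Hence their products separate points of $\xi_{\mathfrak q}\otimes\omega_{1,\mathfrak q}$, and one of them is nonzero on $\kappa$.

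So some $\Theta(f,\varphi)$ generates an irreducible $\xi'$ with $\xi'_{\mathfrak q}=\kappa$. It is a discrete series at infinity. Its Arthur parameter is generic because $\phi$ is bounded, so (B) gives $\rho'$. Then
$$\Delta(\gamma_0)=q^{2r}\prod_i(1-\zeta_q^{2i})(1-\zeta_q^{-2i})$$
is a unit. Let $\gamma$ be the prime-to-$\ell$ part of $\gamma_0$. Then $\Delta(\gamma)$ is still a unit, and Sylow's theorem makes $\gamma$ conjugate to $c$ in $\mathrm{Gal}(F_\infty/F^+)$. ∎

Fix these data and $B_0>0$ with $a_{B_0}(f,\varphi)\neq0$. Scale so that $f,\bar f,\varphi,\bar\varphi$ take values in $O$. Fix neat levels $K\subset K_+\subset U(V_+)(\mathbb A^\infty)$, with $K$ fixing $f$ and $K_+$ fixing $\varphi$.

Put $A=O[\mathrm{Sh}]$ and $\langle a,b\rangle=\sum_s a(s)b(s)$. By multiplicity one, there are two integral Hecke operators acting on $A$ as nonzero multiples of
$$a\mapsto\langle a,\bar f\rangle f,\qquad a\mapsto\langle a,f\rangle\bar f.\tag{2}$$
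Let $S\ni2,\ell$ be a finite set of primes that supports these operators, and outside which all the data are unramified.

Call a prime $\mathfrak p$ of $F^+$ *good* if it is inert in $F$, $F^+_{\mathfrak p}=\mathbb Q_p$ with $p\notin S$, and $\Delta(\mathrm{Frob}_{\mathfrak p})$ is a unit. **A *constant* means a nonzero element of $O$ independent of the good prime $\mathfrak p$.**

Let $\mathfrak p$ be good, and let $L_+\subset V_{+,\mathfrak p}$ be the standard self-dual lattice. If $x\in L_+^r$ and $Q(x)\equiv0 \pmod p$, put
$$J(x)=\prod_{i=1}^{d}(1-p^{2i}),\qquad d=r-\mathrm{rank}(x\bmod pL_+).$$
Otherwise put $J(x)=0$. At the other places above $p$ we always use the standard Schwartz function.

**Lemma 4.** *There are $B>0$ and a $K_+$-invariant indicator function $\varphi'$ away from $p$ such that $a_B(f,\varphi'\otimes J)$ divides a constant. The same holds for $\bar f$.*

*Proof.* Let $U_0=U(\mathbb Z_p)$. Let $U_1$ be its conjugate by $\mathrm{diag}(p^{-1}1_r,1_r)$, which contains $n(b)$ whenever $pb$ is integral. Let $\mathrm{Tr}_i$ denote the sum over $U_i/(U_0\cap U_1)$.

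The cosets in $U_1U_0/U_0$ are represented by elements $n(b)m(a)$. Here $a$ multiplies by $p^{-1}$ a lift of a $k$-dimensional subspace of $\mathbb F_{p^2}^r$, and $pb$ runs over the Hermitian matrices mod $p$ on a complement. By (1) and $\mu(p)=-1$, the function $\mathrm{Tr}_1 1_{L_+^r}$ vanishes off the support of $J$. On that support it equals
$$\sum_k(-p^{2r+1})^k\,p^{(r-k)^2}\binom dk_{p^2}=p^{r^2}\prod_{i=1}^d(1-p^{2i}),$$
by the $q$-binomial theorem. Thus $\mathrm{Tr}_1 1_{L_+^r}=p^{r^2}J$.

Let $\beta_i^{\pm1}$ be the Satake parameters of $\xi'_{\mathfrak p}$. On the normalised spherical vectors of the principal series, the same coset count shows that $\mathrm{Tr}_1$ and $\mathrm{Tr}_0$ act by $p^{r^2}\prod(1+\beta_i^{-1})$ and $\prod(1+\beta_i)$. Hence
$$a_{B_0}(f,\varphi^{\mathfrak p}\otimes\mathrm{Tr}_0J)=p^{-2r}\Delta(\mathrm{Frob}_{\mathfrak p})\,a_{B_0}(f,\varphi).$$

By the Iwasawa decomposition, $\mathrm{Tr}_0J$ is a sum of terms $\omega(n(b)m(a))J$. We may take $a\in GL_r(F)$, integral and invertible at the other places above $p$. Substitute $x\mapsto xa^{-1}$. The left side becomes an $\ell$-integral combination of numbers $a_B(f,\varphi'\otimes J)$, so one of them divides $a_{B_0}(f,\varphi)$.

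For $\bar f$, take the complex conjugate of the identity, noting that $\Delta(\mathrm{Frob}_{\mathfrak p})$ is real. ∎

The roles of $f$ and $\bar f$ are now symmetric. We name them so that $f$ has the Hecke eigenvalues of $\Pi$.

## 4. The special divisor

Fix a good $\mathfrak p$, and put $W=W(\overline{\mathbb F}_p)$. Choose a totally positive $\varpi\in F^+$ that is a uniformiser at $\mathfrak p$ and a unit at the other places above $p$. Put $h=\varpi^{-1}(\,,)$ and $u=\varpi e$, so that $h(u,u)=\varpi$.

Let $V'$ be the standard indefinite space that agrees with $(V,h)$ at all finite places except $\mathfrak p$. At $\mathfrak p$ it is nonsplit, while $V'\oplus Fu$ has a self-dual lattice containing $u$. The stabiliser of this lattice and $K_+^{\mathfrak p}$ define a Shimura variety for $U(V'\oplus Fu)$. We use two standard facts about it [VW; KR; RSZ; LZ, §§2, 6.4, 11–13].

**(K1)** It has a smooth model $\mathcal S$ over $W$. This parametrises polarised abelian schemes $\mathcal A$ with $O_F$-action and level structure, relative to a fixed CM abelian scheme $\mathcal A_0$. Its completion along the basic locus is
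$$U(V_+)(F^+)\backslash\,\mathcal N\times U(V_+)(\mathbb A^{\infty,\mathfrak p})/K_+^{\mathfrak p},$$
where $\mathcal N$ is the unitary Rapoport–Zink space. Each nonzero $x\in V_{+,\mathfrak p}$ defines a divisor $Z(x)\subset\mathcal N$. Intersections of these divisors uniformise the global special cycles.

**(K2)** For a lattice $\Lambda$, the intersection $Z(\Lambda)$ of the $Z(x)$, $x\in\Lambda$, is empty unless $\Lambda$ is $h$-integral. Suppose $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$ and $\dim\Lambda^\vee/\Lambda=2d+1$. Then $Z(\Lambda)$ is a smooth projective variety of dimension $d$, and for nonzero $x_i\in\Lambda$,
$$Z(x_1)\cdots Z(x_d)\cdot Z(\Lambda)=\prod_{i=1}^d(1-p^{2i}).$$

Apply (K2) to $\Lambda=pL_+$. Take $x\in V_{+,\mathfrak p}^r$ with nonzero entries. The lattice $pL_++\langle x\rangle$ is $h$-integral exactly when $x$ lies in the support of $J$. In that case, $r-d$ of the $x_i$ cut out a variety of dimension $d$ in $Z(pL_+)$, and the other $Z(x_i)$ contain it. Therefore
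$$Z(x_1)\cdots Z(x_r)\cdot Z(pL_+)=J(x).\tag{3}$$

Let $\mathcal X\to\mathcal S$ be the special divisor of $u$, at level $K^{\mathfrak p}$. It parametrises in addition a homomorphism $\mathcal A_0\to\mathcal A$ which the level structure identifies with $u$. Its generic fibre comes from a Shimura variety $X/F$ for $U(V')$, of dimension $2r-1$. Along the basic locus it is
$$G(F^+)\backslash Z(u)\times G(\mathbb A^{\infty,\mathfrak p})/K^{\mathfrak p}.$$

Each lattice $L\subset V_{\mathfrak p}$ that is self-dual for $(\,,)$ gives an $r$-dimensional subvariety $C(L)=Z(pL\oplus\langle u\rangle)$ of $Z(u)$. Their images in $\mathcal X$ are indexed by the fixed set $\mathrm{Sh}$.

**Lemma 5** (compare [LRZ]). *The scheme $\mathcal X$ is regular. It is smooth over $W$ except at the points $Z(\Lambda\oplus\langle u\rangle)$, where $\Lambda\subset V_{\mathfrak p}$ is self-dual for $h$. At such a point there are regular parameters with*
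$$p=t_1^{p+1}+\dots+t_{2r}^{p+1}+(\text{higher terms}).$$
*The stabiliser $K^\circ$ of $\Lambda$ acts on the tangent space through the standard representation of $U_{2r}(\mathbb F_p)$ or its dual.*

*Proof.* Let $D=D_0\oplus D_1$ be the Dieudonné module of $\mathcal A[\mathfrak p^\infty]$ at a closed point. That of $\mathcal A_0$ has a basis $e_0,e_1$ with $\mathsf Ve_1=e_0$ and $\mathsf Ve_0=pe_1$. By Grothendieck–Messing theory, first-order deformations of $\mathcal A$ are deformations of the Hodge hyperplane in $D_0/p$. The homomorphism $u$ deforms exactly when the hyperplane still contains $u(e_0)$. So the point is smooth unless $u(e_0)=py$ with $y\in D_0$.

In that case $\mathsf Vy=u(e_1)$. Also $y$ and $u(e_1)$ pair to a unit, because $h(u,u)$ has valuation one. So they span an orthogonal summand of $D$. Its complement has signature $(2r,0)$, and is therefore a sum of copies of the module of $\mathcal A_0$. This gives the stated points. It also identifies the Hodge hyperplane with $\Lambda\otimes\overline{\mathbb F}_p$, which gives the action of $K^\circ$.

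Take $2r-1$ orthonormal vectors in $\Lambda$. Their divisors cut out $\mathrm{Spf}\,W[[t]]$, on which $Z(u)$ is the quasi-canonical divisor of level one [KR, Proposition 8.1]. That divisor is given by an Eisenstein polynomial of degree $p+1$. So the equation of $Z(u)$ has constant term $p$ times a unit, which proves regularity. Its reduction mod $p$ has a leading form of degree at most $p+1$.

This form is semi-invariant under $U_{2r}(\mathbb F_p)$. Diagonal and permutation matrices force it to be a multiple of $(t_1\cdots t_{2r})^a$, or of the shape $\sum c_it_i^{p+1}$. The first is impossible, since the group does not permute the coordinate hyperplanes. In the second, the $c_i$ are equal by Schur's lemma for $SU_{2r}(\mathbb F_p)$. ∎

Let $\mathcal H$ be the spherical Hecke algebra over $O$, away from a large finite set containing $S$ and $p$. Write $a\mapsto a(\Pi)$ for the eigencharacter of $f$. Let $\mathfrak m$ and $\bar{\mathfrak m}$ be the maximal ideals of $f$ and $\bar f$. Since $\bar\rho$ is absolutely irreducible, every automorphic representation belonging to either ideal has a relevant cuspidal base change.

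The scheme $\mathcal X$ is proper unless $F^+=\mathbb Q$ and $r>1$. In that case we use its canonical toroidal compactification [MP]. Along the boundary it is the completion of a line bundle over the boundary. Since $\mathcal X$ has only finitely many nonsmooth points, the boundary and the compactification are smooth over $W$ there. The boundary cohomology is torsion free and parabolically induced, so it vanishes at $\mathfrak m$ and $\bar{\mathfrak m}$. We only use these two localisations, so **we treat $\mathcal X$ as proper**.

Let $Y$ be the special fibre. The cycles $C(L)$ give adjoint Hecke-equivariant maps
$$j:A\to H^{2r}_Y(\mathcal X,O(r)),\qquad j^*:H^{2r}(\mathcal X,O(r))\to A.$$

Take Kudla's special cycle of codimension $r$ attached to $(\varpi^{-1}B,\varphi')$. It is defined over $F$. Let $z_0$ be the pullback to $\mathcal X$ of the class of its closure in $\mathcal S$. The special fibre of $\mathcal S$ is smooth and principal, so vertical cycles on $\mathcal S$ have degree zero on $C(L)$. We may therefore compute $j^*z_0$ with the derived special cycle. Then (K1) and (3) give
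$$\langle j^*z_0,f\rangle=a_B(f,\varphi'\otimes J),\tag{4}$$
and likewise for $\bar f$.

## 5. The special cycle is ramified

Blow up the nonsmooth points. Each exceptional divisor is a $\mathbb P^{2r-1}$ of multiplicity $p+1$. It meets the smooth strict transform of $Y$ transversally, in the Fermat hypersurface.

By the usual formula for tame normal crossings, the vanishing cycles at the point are the reduced cohomology $\mathcal M$ of $\{\sum t_i^{p+1}=1\}$. This lies in degree $2r-1$. Inertia acts through its quotient $\mu_{p+1}$, by scaling the coordinates. We take $\overline{\mathbb Q}_\ell$-coefficients here.

The module $\mathcal M$ is the Weil representation of $U_{2r}(\mathbb F_p)$ [IT, §§2, 4]. By [Ge], it is self-dual and has these properties.

- Its eigenspaces $\mathcal M_\chi$ for the centre $\mu_{p+1}$ are irreducible.
- Its Jacquet module for the Levi $GL_k\times U_{2r-2k}$ is the trivial representation times the smaller Weil representation.
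- For $U_2$, the space $\mathcal M_1$ is Steinberg and the other $\mathcal M_\chi$ are cuspidal.

Also, $\mathcal M_1$ is the primitive cohomology of the Fermat hypersurface.

By [MoP], an irreducible representation of $G(F^+_{\mathfrak p})$ containing the $K^\circ$-type $\mathcal M_\chi$ is a constituent of some
$$\chi_1\times\dots\times\chi_{r-1}\rtimes\pi_\chi,\qquad \chi_i\text{ unramified}.$$
Here $\pi_1$ is an unramified principal series of $U(1,1)$, and for $\chi\neq1$, $\pi_\chi$ is the supercuspidal representation induced from the corresponding type. By Frobenius reciprocity, $\mathcal M_\chi$ occurs once in this induced representation. The central character and the infinitesimal parameter determine the inducing data. So (A) gives:

$(*)$ *The constituents of $\mathcal M$ occur at most once in total in any $L$-packet.*

**Proposition 6.** *The intersection matrix $j^*j$ is the Hecke operator at $\mathfrak p$ with Satake transform*
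$$t=p^{r^2}\prod_{i=1}^r(\alpha_i+\alpha_i^{-1}-p-p^{-1}).$$
*On the spherical vectors of any representation, $t$ factors through the $\mathcal M_1$-isotypic part.*

*Proof.* The pullback of $C(L)$ to the blow-up is its strict transform, plus a linear $\mathbb P^r$ over each nonsmooth point on it. The normal bundle of the strict transform of $Y$ is $-(p+1)$ times the exceptional divisor. Hence
$$C(L)\cdot C(L')=\sum_s\bigl(1-(p+1)P_s\cdot P'_s\bigr)=-(p+1)\sum_sP_s^{\rm prim}\cdot P_s'^{\,\rm prim}.$$
Here $s$ runs over the common nonsmooth points. The classes $P_s,P'_s$ are those of the projectivised tangent spaces in the Fermat hypersurface. This proves the factorisation.

A common point is a lattice $\Lambda$ with $pL+pL'\subset\Lambda\subset L\cap L'$. So the relative position of $L$ and $L'$ is $(1^k,0^{r-k})$ for some $k\le r$. If $k=r$, then $\Lambda$ is unique. The two tangent spaces are then stable under opposite Siegel parabolics of $U_{2r}(\mathbb F_p)$, so they are complementary and the intersection number is $1$.

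Thus $t$ is symmetric in the $y_i=\alpha_i+\alpha_i^{-1}$, has degree one in each, and has leading term $p^{r^2}y_1\cdots y_r$. The representation $\chi_1\times\dots\times\chi_{r-1}\rtimes 1_{U(1,1)}$ is spherical and does not contain $\mathcal M_1$. So $t$ vanishes when $y_r=p+p^{-1}$, and the formula follows. ∎

The next proof uses Proposition 9: each representation with base change $\Pi'$ contributes $\rho_{\Pi'}$ to the cohomology of $X$, in the middle degree only.

**Proposition 7.**

(a) *If $\rho_{\Pi'}$ occurs in $H^{2r-1}(X_{\bar F},\overline{\mathbb Q}_\ell(r))_{\mathfrak m}$, its inertia invariants at $\mathfrak p$ have codimension one.*

(b) *The map $j^*$ is injective on $H^{2r}(\mathcal X,E(r))_{\bar{\mathfrak m}}$.*

*Proof.* At either maximal ideal there is an exact sequence
$$H^{2r-1}(Y)\to H^{2r-1}(X_{\bar F})\to\mathcal V\to H^{2r}(Y)\to0,$$
and $H^{2r}(Y)=H^{2r}(\mathcal X)$. The space $\mathcal V$ of vanishing cycles consists of the automorphic forms on $G$ of level $K^{\mathfrak p}$ and $K^\circ$-type $\mathcal M$.

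Pass to the multiplicity spaces of one irreducible module for the full prime-to-$p$ Hecke algebra. By (A) and $(*)$, we then have $\dim\mathcal V\le1$. So the inertia invariants of $H^{2r-1}(X_{\bar F})$ have codimension at most one. Every $\rho_{\Pi'}$ occurring there is ramified at $\mathfrak p$, because $U(V'_{\mathfrak p})$ is not quasi-split. This proves (a).

For (b), suppose that the multiplicity space in $H^{2r}(Y)$ is nonzero. Then it is isomorphic to $\mathcal V$. The multiplicity space in $H^{2r-1}(X_{\bar F})$ is therefore unramified, hence zero. Inertia acts trivially on $\mathcal V$. So $\mathcal V$ comes from an automorphic representation $\pi'$ whose tempered component $\pi'_{\mathfrak p}$ contains $\mathcal M_1$.

If $t\neq0$ at the parameters of $\pi'_{\mathfrak p}$, then by Proposition 6 the spherical constituent of its principal series contains $\mathcal M_1$. That constituent is therefore $\pi'_{\mathfrak p}$. So $j^*j\ne0$, and $j^*$ is injective on our one-dimensional space.

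Suppose $t=0$. Then $\pi'_{\mathfrak p}$ is the constituent containing $\mathcal M_1$ in $\chi_1\times\dots\times\chi_{r-1}\rtimes\mathrm{St}$. We may assume that the $\alpha_i=\chi_i(p)$ satisfy $|\alpha_1|\le\dots\le|\alpha_{r-1}|\le1$.

The Iwahori-fixed line of $\mathcal M_1$ is spherical for $GL_r$ and Steinberg for $U(1,1)$. So the rank one intertwining operators act on it by $(1-p^{-2}x)/(1-x)$ for $GL_2$, and by $(x-p^{-1})/(1-x)$ for $U(1,1)$, up to nonzero factors. For $\chi_i\rtimes\mathrm{St}$, three such factors combine to $(1-p^{-3}\alpha_i)/(1-\alpha_i)$. The Langlands operator thus acts on $\mathcal M_1$ by a product of terms
$$\frac{1-p^{-2}x}{1-x}\quad\text{or}\quad\frac{1-p^{-3}x}{1-x},\qquad|x|<1.$$
None vanishes, so $\pi'_{\mathfrak p}$ is a Langlands quotient. As it is tempered, all the $\chi_i$ are unitary.

The same $L$-packet on $U(V'_{\mathfrak p})$ then contains the constituents of $\chi_1\times\dots\times\chi_{r-1}\rtimes1_{U(2)}$. One of these has a vector fixed by the special maximal compact subgroup containing our level. By (A), it contributes to the multiplicity space in $H^{2r-1}(X_{\bar F})$, which was zero. This is a contradiction. ∎

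Put $H=H^{2r-1}(X_{\bar F},O(r))_{\mathfrak m}$. By genericity, $H$ is torsion free and the other localised cohomology groups vanish. So each cycle of codimension $r$ on $X$ has a class in $H^1(F,H)$.

**Proposition 8.** *There is such a class $z$ with the following property. If $a\in\mathcal H$ kills the restriction of $z$ to the inertia group $I_{\mathfrak p}$, then $t(\Pi)$ divides a constant times $a(\Pi)$.*

*Proof.* By Lemma 4, (4) and (2), there is a constant $b$ and there are classes $z,z'\in H^{2r}(\mathcal X,O(r))$, coming from cycles over $F$, with
$$j^*z=bf,\qquad j^*z'=b\bar f.$$
Project them to the $\mathfrak m$-part and the $\bar{\mathfrak m}$-part respectively. By Propositions 6 and 7(b), we have $t(\Pi)z'=b\,j(\bar f)$ modulo torsion.

The $\mathfrak m$-part of $H^{2r}(\mathcal X[1/p],O(r))$ is $H^1(I_{\mathfrak p},H)$. So if $a$ is as stated, then $az$ comes from some $v\in H^{2r}_Y(\mathcal X,O(r))$. The intersection pairing is integral, and it is symmetric on classes supported on $Y$. Therefore
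$$t(\Pi)\,(v\cdot z')=b\,(v\cdot j\bar f)=b\,\langle j^*(az),\bar f\rangle=b^2\langle f,\bar f\rangle\,a(\Pi).$$
Finally, $\langle f,\bar f\rangle\neq0$ is a constant. ∎

## 6. Proof of Theorem 1

Let $T\subset\rho$ be a lattice, and put $T^*=\mathrm{Hom}(T,O(1))$, a lattice in $\rho^c$. Conjugation identifies the Selmer groups of $\rho$ and $\rho^c$. Suppose for contradiction that $s\in H^1_f(F,T^*)$ is not torsion.

### Two preparations, independent of $\mathfrak p$

The level at $\ell$ is fixed, and only finitely many inertial types occur at a fixed level. So for each $w\mid\ell$ there is a finite extension $L_w/F_w$ over which $H\otimes E$ is semistable for every good $\mathfrak p$.

*Local conditions.* Consider the cocycles $G_{L_w}\to T\otimes E/O$ whose associated finite extensions are torsion semistable. They form a cofinitely generated $O$-module, so its divisible part has finite index. By (F), the divisible part comes from $H^1_g(L_w,\rho)=H^1_f(L_w,\rho)$, which is orthogonal to $s$.

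Multiplying $s$ by a constant, we may thus assume that it is orthogonal at $w\mid\ell$ to every class that becomes torsion semistable over $L_w$. We may also assume that $s$ vanishes at the other places above $S$, where $H^1(F_w,T^*)$ is finite.

*A congruence element.* Let $R$ be the Noetherian ring classifying deformations of $\bar\rho$ that are unramified outside $S$, have conjugate self-dual trace, and have torsion semistable finite quotients over each $L_w$. Let $\mathfrak a$ be the kernel of the point $R\to O$ given by $\rho$.

By (F) and purity, the tangent space at this point embeds in $H^1_f(F^+,\mathrm{ad}\,\rho)$. This is zero by (E). So $\mathfrak a$ vanishes after localising at $\mathfrak a$, and there is $\eta\in R$ with
$$\eta\,\mathfrak a=0,\qquad\eta(\Pi):=\eta\bmod\mathfrak a\neq0.$$

### The class $s$ has bounded order at good primes

Let $\mathfrak p$ be good. Let $\mathbb T$ be the image of $\mathcal H$ in $\mathrm{End}(H)$, and let $\mathfrak n$ be the image of the kernel of $a\mapsto a(\Pi)$. The ring $\mathbb T$ is reduced. We have $\mathbb T/\mathfrak n=O/\lambda^m$ with $m<\infty$, since $\rho$ is unramified at $\mathfrak p$. Proposition 8, applied to the kernel of $\mathcal H\to\mathbb T$, gives
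$$t(\Pi)\mid\text{constant}\cdot\lambda^m.\tag{5}$$

By Proposition 9 and Carayol's theorems [Car], there is a Galois representation on a free $\mathbb T$-module $P$ of rank $2r$ with $P/\mathfrak nP\cong T/\lambda^m$. The algebra $\mathbb T[G_F]$ acts on $H$ through $\mathrm{End}_{\mathbb T}(P)$. Hence $H=P\otimes_{\mathbb T}M$ for some $\mathbb T$-module $M$.

Inertia at $\mathfrak p$ acts trivially on $\bar\rho$, so it acts on $P$ through $\mathbb Z_\ell(1)$. Let $\sigma$ be a generator. Let $\mathrm{Fr}$ be the square of an arithmetic Frobenius element of $F^+_{\mathfrak p}$. Put
$$N=H\cap(\sigma-1)(H\otimes E),\qquad \Phi=N/(\sigma-1)H\subset H^1(I_{\mathfrak p},H),\qquad x=z(\sigma).$$
Then $x\in N$, because $H^1(F_{\mathfrak p},H\otimes E)=0$.

By Proposition 7(a), the image of $\sigma-1$ is a line over each factor field of $\mathbb T\otimes E$. Let $k\in P$ lie on these lines, and let $\nu:P\to\mathbb T$ be linear. Write $\nu$ also for the induced map $H\to M$. Then
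$$\nu(k)\,n=k\otimes\nu(n)\quad(n\in N),\qquad k\otimes M\subset N.\tag{6}$$
Both statements can be checked over the factor fields, where they are clear.

Take $k\in(\sigma-1)P$ in (6). It follows that the matrix entries of $\sigma-1$ kill $\Phi$. Modulo these entries, $P$ is a deformation classified by $R$. Moreover $\mathfrak n$ is then generated by the image of $\mathfrak a$, since Hecke operators are polynomials in the coefficients of characteristic polynomials of Galois elements. So $R$ acts on $\Phi$, and
$$\eta\,\mathfrak n\,\Phi=0.\tag{7}$$

Next we apply global duality. Any linear form $M/\mathfrak nM\to E/O$ sends $z$ to a class in $H^1(F,T\otimes E/O)$. Its local pairings with $s$ vanish away from $\mathfrak p$:

- At $w\mid\ell$, the cycle class $z$ is de Rham [NN], hence semistable over $L_w$. So its image is torsion semistable.
- At the other places above $S$, the class $s$ vanishes.
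- At the remaining places, both classes are unramified, by weights.

So the pairing at $\mathfrak p$ vanishes too. That pairing evaluates $s(\mathrm{Fr})$ on the value of the cocycle at $\sigma$. Choose $\nu:P\to\mathbb T$ lifting the linear form $s(\mathrm{Fr})$ on $T/\lambda^m$. We have shown that
$$\nu(x)\in\mathfrak nM.\tag{8}$$

We now produce vectors $k$. By Proposition 7(a), each local parameter at $\mathfrak p$ is the sum of an unramified part and one conjugate-symplectic piece. There are two cases.

- The piece is the two-dimensional Steinberg parameter. Then $\det\sigma=1$, and $\mathrm{Fr}$ acts on the line by $p^2$.
- The piece is a ramified character whose restriction to $\mathbb Q_p^\times$ is unramified quadratic. Then $\det\sigma$ is a nontrivial $(p+1)$-th root of unity, and $\mathrm{Fr}$ acts on the line by $-p$.

With $\delta=\det\sigma\in\mathbb T$, the operator
$$D=\mathrm{Fr}+p-p(1+\delta+\dots+\delta^p)$$
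kills the line in both cases. Modulo $\mathfrak n$ it equals $\mathrm{Fr}-p^2$.

For $y\in P$, put $k=\mathrm{adj}(D)\,y$, where $\mathrm{adj}$ is the adjugate. This vector lies on the line in each factor: either $\ker D$ is that line, or $\mathrm{adj}(D)=0$. By (6) and (8), the class of $\nu(k)x$ lies in $\mathfrak n\Phi$. By (7), $\eta\,\nu(k)$ kills the class of $x$. Proposition 8 and (5) now give
$$t(\Pi)\ \Big|\ \text{constant}\cdot s(\mathrm{Fr})\bigl(\mathrm{adj}(\mathrm{Fr}-p^2)\,y\bigr)\qquad\text{for all }y\in T.$$

The eigenvalues of $\mathrm{Fr}$ on $T$ are $p\alpha_i^{\pm1}$. So $\det(\mathrm{Fr}-p^2)$ is a unit times $t(\Pi)$, which is nonzero by temperedness. By Cramer's rule, a constant times $s(\mathrm{Fr})\circ(\mathrm{Fr}-p^2)^{-1}$ is integral. Equivalently, there is a constant $b_0$ with
$$b_0\,s(\mathrm{Fr})\in(\mathrm{Fr}-1)T^*\qquad\text{for every good }\mathfrak p.\tag{9}$$

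### The contradiction

Let $F'$ be the compositum of $F_\infty$ and a finite Galois extension of $F^+$ that trivialises the reduction of a lattice in $\rho'$. The Lie algebra of $\mathrm{Gal}(F'/F)$ is reductive. It acts semisimply on $\rho^c$, without invariants. So $H^1(\mathrm{Gal}(F'/F),\rho^c)=0$. Hence $s$ restricts to a nonzero equivariant homomorphism on $G_{F'}$, whose image spans $\rho^c$.

Let $\tau\in G_{F'}$. By Chebotarev, $\tau\gamma$ is a limit of Frobenius elements at primes of degree one. These primes are eventually good, since $\Delta(\tau\gamma)$ is a unit. Also $(\tau\gamma)^2$ acts trivially on $T^*$. So (9) gives $s((\tau\gamma)^2)=0$. Comparing with $\tau=1$, we get
$$s(\gamma\tau\gamma^{-1})=-s(\tau)\qquad(\tau\in G_{F'}).$$

Replace $\tau$ by $g\tau g^{-1}$ with $g\in G_F$. This yields $\rho^c(\gamma g\gamma^{-1})=\rho^c(g)$. Hence $\Pi\cong\Pi^c$, and by cyclic base change $\Pi$ descends to a regular algebraic cuspidal representation over $F^+$.

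The Galois representation of the descent extends $\rho^c$ and factors through $\mathrm{Gal}(F_\infty/F^+)$. By Schur's lemma $\gamma$ acts as a scalar, and hence so does $c$. But complex conjugation has trace zero in the Galois representation of a regular algebraic cuspidal representation of $GL_{2r}$ over a totally real field [CL]. This contradiction proves Theorem 1. ∎

## 7. The Galois action on cohomology

This section is independent of §§3–6. Depending on the convention for the Shimura datum, one obtains either $\rho_{\Pi'}$ or $\rho_{\Pi'}^c$ throughout. Theorem 1 is insensitive to this choice.

**Proposition 9.** *Let $V'$ be standard indefinite of dimension $2r$, and let $\Pi'$ be relevant with $\rho_{\Pi'}$ irreducible. Let $\pi^\infty$ be the finite part of a member of its packet. The multiplicity space of $\pi^\infty$ in the $\overline{\mathbb Q}_\ell(r)$-cohomology of the Shimura variety is $\rho_{\Pi'}$, in degree $2r-1$.*

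*Proof.* The boundary does not contribute. By (A) and Matsushima's formula, the multiplicity space lies in degree $2r-1$ and has dimension $2r$. The $2r$ discrete series give $2r$ distinct Hodge types, hence distinct Hodge–Tate weights. Let $\mathcal W$ be its semisimplification.

At almost every prime $w$ of $F$ of degree one, Frobenius on $\mathcal W$ satisfies the characteristic polynomial of $\rho_{\Pi'}(\mathrm{Frob}_w)$. This is the Eichler–Shimura relation, proved for Hodge type data in [Wu].

To reduce to that case, choose an imaginary quadratic field $k\not\subset F$ in which the residue characteristic splits. Choose a CM type of $Fk$ induced from $k$ at the definite places, and from the appropriate embedding of $F$ at the indefinite place. The product of our datum with this toric datum is of Hodge type, acting on $(V'\otimes_FFk)\oplus Fk$. Its reflex field lies in $Fk$, in which $w$ splits.

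Let $\mathbf G$ be the Zariski closure of the Galois image on $\rho_{\Pi'}\oplus\mathcal W$. It is reductive. By density, every eigenvalue of $g\in\mathbf G$ on $\mathcal W$ is an eigenvalue of $g$ on $\rho_{\Pi'}$.

By Sen's theorem, a maximal torus $\mathbf T$ has $2r$ distinct weights on $\mathcal W$. They must then be exactly the weights of $\rho_{\Pi'}$. So the two restrictions to $\mathbf G^\circ$ are isomorphic and multiplicity free. By Clifford theory, $\rho_{\Pi'}=\mathrm{Ind}_{\mathbf G_1}^{\mathbf G}\rho_0$ with $\rho_0$ irreducible on $\mathbf G^\circ$. Then $\mathcal W$ contains $\rho_0\otimes\chi$ for some character $\chi$ of $\mathbf G_1/\mathbf G^\circ$. It suffices to show that $\chi=1$.

Each component of $\mathbf G_1$ contains an element $g$ normalising $\mathbf T$ and a Borel subgroup containing it. Let $\nu$ be the highest weight of $\rho_0$, and let $g$ act on its line by $b$. Then $\chi(g)\,b\,\nu(t)$ is an eigenvalue of $gt$ on $\rho_{\Pi'}$, for all $t\in\mathbf T$.

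A cycle $\nu_1,\dots,\nu_n$ of $g$ on the weights contributes a factor $X^n-b'\,\nu_1(t)\cdots\nu_n(t)$ to the characteristic polynomial, with $b'$ independent of $t$. So $\nu$ is the average of a cycle whose factor vanishes identically at $X=\chi(g)b\nu(t)$. For an invariant Euclidean norm, no weight is longer than $\nu$. By strict convexity the cycle is $\{\nu\}$, and so $\chi(g)=1$. ∎

## 8. Proof of Corollary 2

We check the hypotheses of Theorem 1 for large $\ell$.

*Hypothesis (1).* For an elliptic curve, $\Pi$ exists by [NT] and base change, and (1) follows from Serre's open image theorem.

If $\Pi_w$ is supercuspidal, its parameter is a twist of an irreducible representation of a fixed finite group. So $\bar\rho$ is absolutely irreducible for large $\ell$. If $\rho$ became reducible over $F(\mu_{\ell^\infty})$, it would be isomorphic to its twist by a nontrivial finite order character of that extension. For large $\ell$ this is impossible, because the character is ramified above $\ell$ and $\Pi$ is not.

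*Hypothesis (2).* Fix a prime $p$ that splits completely in $F$ and at which $\Pi$ is unramified. By temperedness, no ratio of two Satake parameters at a place above $p$ equals $p$. This remains true modulo $\lambda$ for large $\ell$. By Chebotarev, it then holds at infinitely many such primes.

By [YZ, Theorem 1.5], the localised cohomology vanishes below the middle degree, and the compactly supported cohomology vanishes above it. The two agree because $\bar\rho$ is absolutely irreducible. This gives (2). ∎

## References

- [BD] M. Bertolini, H. Darmon, *Iwasawa's main conjecture for elliptic curves over anticyclotomic $\mathbb Z_p$-extensions*, Ann. of Math. 162 (2005).
- [Ca] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012); *Monodromy and local-global compatibility for $l=p$*, Algebra Number Theory 8 (2014).
- [Car] H. Carayol, *Formes modulaires et représentations galoisiennes à valeurs dans un anneau local complet*, Contemp. Math. 165 (1994).
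- [CH] G. Chenevier, M. Harris, *Construction of automorphic Galois representations, II*, Camb. J. Math. 1 (2013).
- [CL] A. Caraiani, B. V. Le Hung, *On the image of complex conjugation in certain Galois representations*, Compos. Math. 152 (2016).
- [Co] M. Corato-Zanarella, *First explicit reciprocity law for unitary Friedberg–Jacquet periods*, arXiv:2602.09831.
- [CZ] R. Chen, J. Zou, *Arthur's multiplicity formula for even orthogonal and unitary groups*, arXiv:2103.07956.
- [Ge] P. Gérardin, *Weil representations associated to finite fields*, J. Algebra 46 (1977).
- [GI] W. T. Gan, A. Ichino, *The Gross–Prasad conjecture and local theta correspondence*, Invent. Math. 206 (2016).
- [IT] N. Imai, T. Tsushima, *Geometric construction of Heisenberg–Weil representations for finite unitary groups and Howe correspondences*, arXiv:1812.10226.
- [KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, *Endoscopic classification of representations: inner forms of unitary groups*, arXiv:1409.3731.
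- [KR] S. Kudla, M. Rapoport, *Special cycles on unitary Shimura varieties I*, Invent. Math. 184 (2011).
- [Li] T. Liu, *Torsion $p$-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. ENS 40 (2007).
- [LRZ] C. Li, M. Rapoport, W. Zhang, *Quasi-canonical AFL and arithmetic transfer conjectures at parahoric levels*, arXiv:2404.02214.
- [LTXZZ] Y. Liu, Y. Tian, L. Xiao, W. Zhang, X. Zhu, *On the Beilinson–Bloch–Kato conjecture for Rankin–Selberg motives*, Invent. Math. 228 (2022).
- [LZ] C. Li, W. Zhang, *Kudla–Rapoport cycles and derivatives of local densities*, J. Amer. Math. Soc. 35 (2022).
- [Mœ] C. Mœglin, *Classification et changement de base pour les séries discrètes des groupes unitaires $p$-adiques*, Pacific J. Math. 233 (2007); *Comparaison des paramètres de Langlands et des exposants à l'intérieur d'un paquet d'Arthur*, J. Lie Theory 19 (2009).
- [Mok] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. Amer. Math. Soc. 235 (2015).
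- [MoP] A. Moy, G. Prasad, *Jacquet functors and unrefined minimal K-types*, Comment. Math. Helv. 71 (1996).
- [MP] K. Madapusi Pera, *Toroidal compactifications of integral models of Shimura varieties of Hodge type*, Ann. Sci. ENS 52 (2019).
- [Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. ENS 51 (2018).
- [NN] J. Nekovář, W. Nizioł, *Syntomic cohomology and $p$-adic regulators for varieties over $p$-adic fields*, Algebra Number Theory 10 (2016).
- [NT] J. Newton, J. Thorne, *Symmetric power functoriality for Hilbert modular forms*, arXiv:2212.03595.
- [P] H. Peng, *On the Beilinson–Bloch–Kato conjecture for polarized motives*, arXiv:2509.18615.
- [RSZ] M. Rapoport, B. Smithling, W. Zhang, *Arithmetic diagonal cycles on unitary Shimura varieties*, Compos. Math. 156 (2020).
- [Sw] N. Sweeting, *On the Bloch–Kato conjecture for some four-dimensional symplectic Galois representations*, arXiv:2503.19226.
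- [Th] J. Thorne, *On the vanishing of adjoint Bloch–Kato Selmer groups of irreducible automorphic Galois representations*, arXiv:2207.04925.
- [VW] I. Vollaard, T. Wedhorn, *The supersingular locus of the Shimura variety of GU(1,n−1) II*, Invent. Math. 184 (2011).
- [Wu] Z. Wu, *$S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas*, arXiv:2110.10350.
- [Ya] S. Yamana, *L-functions and theta correspondence for classical groups*, Invent. Math. 196 (2014).
- [YZ] X. Yang, X. Zhu, *On the generic part of the cohomology of Shimura varieties of abelian type*, arXiv:2505.04329.
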